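\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bB}{\mathbf B}
\newcommand{\dd}{\mathsf d}
\newcommand{\LS}{\mathrm{LS}}

\begin{document}

\title[Local smoothing for generic metrics]{On Local Smoothing Estimates for Generic Metrics in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an open dense set of metrics on a closed $n$-manifold, we prove the sharp local smoothing estimate for the wave equation when $p>2+2.651\ldots/n+O(n^{-2})$. For large $n$ this crosses the threshold $2+8/(3n)+O(n^{-2})$ of Minicozzi and Sogge, below which the estimate is false for some metrics. The proof runs polynomial partitioning as a recursive algorithm and applies, at every level, a polynomial Wolff axiom for generic geodesics.
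\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of results}

We prove sharp local smoothing estimates on generic Riemannian manifolds of large dimension, for exponents at which they fail on some manifolds.

Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $n$, and put $d:=n-1$. Let $I\subset(0,\operatorname{inj}(M,g))$ be a compact interval of positive length. We say that $\LS(p)$ holds if
\[
\|e^{it\sqrt{-\Delta_g}}f\|_{L^p(M\times I)}\lesssim_s\|f\|_{W^{s,p}(M)}
\quad\text{for all } s>d\Big(\frac12-\frac1p\Big)-\frac1p .
\]
Sogge \cite{S1} conjectured the Euclidean version of this estimate for $p\ge 2n/(n-1)$, and a proof has recently been announced \cite{O}. We do not use it. On a manifold the range depends on the metric, and the worst case is essentially known.

\begin{theorem}[Minicozzi--Sogge \cite{MS}, Gan--He--Li--Wu \cite{GHLW}]
Let $n\ge3$, and put $p_n^+:=2+\frac8{3n-3}$ for odd $n$ and $p_n^+:=2+\frac8{3n-2}$ for even $n$. There are metrics for which $\LS(p)$ fails whenever $p<p_n^+$. For every metric, $\LS(p)$ holds for $p\ge p_n^+$ if $n$ is odd, and for $p\ge p_n^++O(n^{-3})$ if $n$ is even.
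\end{theorem}

The even case is improved further in \cite{W2}. The metrics of \cite{MS} are very special, which leads to the following question.

\begin{question}\label{question}
Does $\LS(p)$ hold for some $p<p_n^+$ on an open dense set of metrics?
\end{question}

We answer it for all large $n$, of either parity. For $1\le j\le n$ put
\[
c_j:=\min\{n-j,\lfloor d/2\rfloor\},\qquad h_j:=\frac{c_j(c_j-1)}{2n-1-c_j}.
\]
For $2\le k\le n-1$ put
\[
\beta(n,k):=\min\Big\{d\prod_{j=k}^{n-1}\frac{j-1+h_j}{j+h_j},\ n-k+1\Big\},\qquad
\beta_n:=\max_k\beta(n,k).
\]
Finally, let
\[
p_\beta:=2+\frac{4(2\beta+d)}{d(4\beta+d)},\qquad
p(n):=2+\frac{n-2}{n-5}\,(p_{\beta_n}-2).
\]

\begin{theorem}\label{main}
Let $M$ be a closed manifold of dimension $n\ge6$. There is an open dense set $\mathcal G$ of smooth metrics on $M$ such that $\LS(p)$ holds for every $g\in\mathcal G$, every $I$ and every $p(n)<p<\infty$.
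\end{theorem}

The set $\mathcal G$ is given by an explicit condition on Jacobi fields (Definition \ref{defG}).

\begin{corollary}\label{asymp}
As $n\to\infty$,
\[
p(n)=2+\Lambda n^{-1}+O(n^{-2}),\qquad \Lambda=2.651\ldots<8/3 .
\]
In particular, $p(n)<p_n^+$ for all sufficiently large $n$.
\end{corollary}

To our knowledge, no sharp local smoothing estimate below $p_n^+$ was known for generic metrics in any dimension. Theorem \ref{main} gives nothing new in low dimensions, where Question \ref{question} is left open, and we do not claim that $\Lambda$ is optimal. However, $\Lambda$ cannot be replaced by the Euclidean value $2$.

\begin{proposition}\label{lower}
If $g\in\mathcal G$, then $\LS(p)$ fails whenever
\[
2\le p<2+\frac{10}{6d-3\lfloor d/2\rfloor}=2+\frac{20}{9n}+O(n^{-2}).
\]
\end{proposition}

Let $\dd$ be the Riemannian distance, write $z=(x,t)$, and put $\psi(z;y):=t-\dd(x,y)$. By the Hadamard parametrix \cite{S2}, the part of $e^{it\sqrt{-\Delta_g}}$ at frequency $\sim\lambda$ is, for $t\in I$ and up to a kernel of size $O(\lambda^{-N})$, a finite sum of operators $\lambda^{d/2}S$ with
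\[
Sf(z):=\int\cK_z(y)f(y)\,dy,\qquad
\cK_z(y):=\lambda\int e^{i\lambda\tau\psi(z;y)}\mathfrak a(z,y,\tau)\,d\tau .
\]
The amplitude $\mathfrak a$ is bounded in $C^\infty$ uniformly in $\lambda$. On its support $\tau\sim1$, and $(z,y)$ lies in an arbitrarily small neighborhood of a point $(z_0,y_0)$ with $t_0=\dd(x_0,y_0)\in I$. We use Fermi coordinates $x=(x',x_n)$, $y=(y',y_n)$ in which the geodesic from $y_0$ to $x_0$ is the last axis, and we take $f$ supported near $y_0$. Then $\LS(p)$ follows from
\begin{equation}\label{goal}
\|Sf\|_p\lesssim_\varepsilon\lambda^{\varepsilon-n/p}\|f\|_p\quad\text{for all }\varepsilon>0 .
\end{equation}
For $0<\delta\le1$ let
\[
\cN_\delta(f):=\sup_\kappa\ \lambda\delta^{-d}\int_{\kappa\times\R}|f|^2,
\]
where $\kappa$ ranges over the cubes of side $\delta$ in $\R^d$. We shall deduce \eqref{goal} from the following local estimate.

\begin{proposition}\label{local}
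Let $g\in\mathcal G$, $0<\beta<\beta_n$ and $p=p_\beta$. Let $1\le R\le\lambda$ and $\delta=R^{-1/2}$. For every cube $B\subset\R^n$ of side $R/\lambda$,
\[
\int_{B\times\R}|Sf|^p\lesssim_\varepsilon\lambda^{\varepsilon-n}\|f\|_2^2\,\big(R^{1/2}\cN_\delta(f)\big)^{p/2-1}.
\]
\end{proposition}

The study of local smoothing through decoupling goes back to Wolff \cite{Wol}; see \cite{BD,BHS} for the range $p\ge2+4/d$. Wang and Wu \cite{WW} combined refined decoupling with two-ends incidence estimates, and this scheme was carried to variable coefficients in \cite{GHLW,GWX}. Section \ref{sec:local} follows it. For oscillatory integrals and Kakeya or Nikodym sets, improvements on the worst case under generic or non-compression hypotheses are known in odd dimensions \cite{Bo,S3,DGGZ,GLX,BHR}. The closest result is that of Guo, Liu and Xi \cite{GLX}, who use the order of vanishing of a determinant to gain less than half a dimension for Kakeya sets. Our passage from geodesics to waves costs several dimensions, so we need a much larger gain.

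We obtain it with the method that X.~Wang \cite{W1} applied to the cone restriction argument of Ou and Wang \cite{OW}, and which originates in \cite{G,HR,HRZ,Z,HZ}. Polynomial partitioning is run as a recursive algorithm. The terminal family of tubes is then traced back to its ancestors, where directions are counted by polynomial Wolff axioms. The axioms for straight lines are not available for geodesics. Our substitute, Lemma \ref{PWA}, uses minors of all sizes. The determinant of $d$ Jacobi fields may vanish to order about $n^2$, but generically the minors of corank $q$ vanish to order at most $n^2/(4q)$. This yields a gain proportional to $n$. A second new step, in Section \ref{sec:global}, removes the powers of $R$ lost in Proposition \ref{local} at a cost of $O(n^{-2})$ in $p$.

\subsection{Structure of the article}
Section \ref{sec:prelim} defines $\mathcal G$, proves the polynomial Wolff axiom and prepares the wave packet analysis. Section \ref{sec:alg} contains the recursive algorithm, which gives a Nikodym-type inequality. Section \ref{sec:proof} proves the results stated above.

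\subsection{Notational conventions}
Throughout, $\eta>0$ is a small parameter, and implicit constants may depend on $g$, $I$, $\beta$ and $\eta$. In Sections \ref{sec:PWA} and \ref{sec:alg} we put $K:=\lceil\delta^{-\eta}\rceil$, and elsewhere $K:=\lceil\lambda^\eta\rceil$. We assume that $K$ is large. We write $A\lessapprox B$ if $A\lesssim K^{C}B$ with $C$ independent of $\eta$. A quantity is \emph{negligible} if it is $O_N(\lambda^{-N}\|f\|_2)$ for every $N$, and such terms are dropped. The $r$-neighborhood of $Z$ is $N_rZ$, and $\wedge^rV$ is the matrix of $r\times r$ minors of $V$.

\section{Preliminaries}\label{sec:prelim}
\subsection{The generic condition}
Let $V(s)$ be a smooth $d\times d$ matrix function. Its Taylor series at $s_0$ has a Smith normal form with diagonal entries $(s-s_0)^{e_l}$, where $\infty\ge e_1\ge\dots\ge e_d\ge0$. Put $a_i:=\#\{l:e_l\ge i\}$ for $i\ge1$. Then $\wedge^{d-q}V$ vanishes at $s_0$ to order exactly
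\begin{equation}\label{Eq}
E_q:=\sum_{l>q}e_l=\sum_i(a_i-q)_+ .
\end{equation}
We define
\[
\mathfrak n(V,s_0):=\sum_ia_i^2=E_0+2\sum_{q=1}^{d-1}E_q .
\]
These numbers are unchanged if we reparametrize $s$, or multiply $V$ on either side by an invertible smooth matrix function.

\begin{definition}\label{defG}
A metric belongs to $\mathcal G$ if $\mathfrak n(V,s_0)\le n^2$ for all $s_0$, whenever the columns of $V$ are $d$ linearly independent normal Jacobi fields along a unit speed geodesic, written in a parallel orthonormal frame.
\end{definition}

\begin{lemma}\label{generic}
The set $\mathcal G$ is open and dense in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
Orders of vanishing are upper semicontinuous. The pairs consisting of a unit tangent vector and a $d$-dimensional space of normal Jacobi fields form a compact set. Hence $\mathcal G$ is open.

For density, take $s_0=0$ and $N=n^2+1$, and work over $\mathcal R:=\R[s]/(s^N)$. Replacing each $e_l$ by $\min\{e_l,N\}$ does not affect whether $\mathfrak n>n^2$.

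\emph{Step 1.} Consider symmetric $A=\sum_{i<N}A_is^i$ with $A_1$ positive definite. Call $A$ \emph{bad} if $\mathfrak n(P+AQ,0)>n^2$ for some real $d\times d$ matrices $P,Q$ with $\ker P\cap\ker Q=0$. We show that the bad $A$ form a semialgebraic set of codimension at least $2n$.

Fix exponents $(e_l)$, and let $\Sigma$ be the set of triples $(P,Q,A)$ for which $V=P+AQ$ has these exponents. At a point of $\Sigma$, choose bases $(u_l)$, $(u_l^*)$ of $\mathcal R^d$ such that $u_l^{*T}Vu_{l'}$ is $s^{e_l}$ for $l=l'$ and $0$ otherwise. The matrices with given exponents form an orbit of $GL_d(\mathcal R)^2$. So a tangent vector to a stratum of $\Sigma$ has $\dot V=UV+VU'$ for some $U,U'$, and therefore
\begin{equation}\label{conditions}
\text{the coefficient of $s^{i-1}$ in $u_l^{*T}\dot Vu_{l'}$ vanishes for }1\le i\le N,\quad l,l'\le a_i .
\end{equation}

These $\sum a_i^2$ conditions are independent, even on the subspace $\dot Q=\dot A_0=0$. Indeed, the $i$-th group involves only $\dot P,\dot A_1,\dots,\dot A_{i-1}$. The last of these variables enters as $u_l^*(0)^T\dot Pu_{l'}(0)$ if $i=1$, and as $u_l^*(0)^T\dot A_{i-1}Qu_{l'}(0)$ if $i\ge2$. Since $\dot P$ is arbitrary and $\dot A_{i-1}$ is an arbitrary symmetric matrix, it suffices to check that the $2a_2$ vectors $u_l^*(0)$, $Qu_l(0)$ with $l\le a_2$ are independent. Suppose $u^*(0)=Qu(0)$, where $u^*$ and $u$ are real combinations of the corresponding basis vectors. From $Vu\equiv0\pmod{s^2}$ we get $V(0)u'(0)+A_1Qu(0)=0$. Pairing with $u^*(0)$, which annihilates $V(0)$, gives $u^*(0)^TA_1u^*(0)=0$. So $u^*(0)=Qu(0)=0$. Then $Pu(0)=V(0)u(0)=0$, and $u(0)=0$.

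Thus $\Sigma$ has codimension at least $\sum a_i^2$. The pair $(P,Q)$ has $2d^2$ parameters, and $GL_d(\R)$ acts freely on each fiber of $\Sigma$ over $A$. So the projection of $\Sigma$ to $A$ has codimension at least $\sum a_i^2-d^2$. For bad exponents this is at least $n^2+1-d^2=2n$.

\emph{Step 2.} Normal Jacobi fields solve $Y''+\mathsf R(s)Y=0$ with $\mathsf R$ symmetric. Let $Y_0,Y_1$ be the matrix solutions with initial data $(\mathrm{Id},0)$ and $(0,\mathrm{Id})$, and put $A_{\mathsf R}:=Y_0^{-1}Y_1$. The matrices in Definition \ref{defG} are $Y_0(P+A_{\mathsf R}Q)$. Constancy of the Wronskian gives $A_{\mathsf R}'=(Y_0^TY_0)^{-1}$. Hence $A_{\mathsf R}$ is symmetric and equals $s\,\mathrm{Id}+O(s^3)$. Its coefficient of $s^{i+3}$ is a nonzero multiple of the coefficient of $s^i$ in $\mathsf R$, plus a function of the earlier ones. Consequently
\[
(\mathsf R\bmod s^{N-3},A_0,G,C)\longmapsto A:=A_0+G(\mathrm{Id}+A_{\mathsf R}C)^{-1}A_{\mathsf R}G,
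\]
with $A_0,G,C$ symmetric and $G$ positive definite, is a semialgebraic injection between spaces of equal dimension. If $A_{\mathsf R}$ is bad then so is $A$, because
\[
P'+AQ'=G(\mathrm{Id}+A_{\mathsf R}C)^{-1}(P+A_{\mathsf R}Q)
\]
for $Q'=G^{-1}(Q-CP)$ and $P'=GP-A_0Q'$. So the jets $\mathsf R$ with bad $A_{\mathsf R}$ have codimension at least $2n$.

\emph{Step 3.} In Fermi coordinates $(x',s)$ along a geodesic, subtract $\langle\mathsf R_1(s)x',x'\rangle\,ds^2$ from the metric. This classical perturbation keeps the geodesic and its parallel frame, and replaces $\mathsf R$ by $\mathsf R+\mathsf R_1$. So the semialgebraic map sending a jet of the metric, a direction and a frame to the jet of $\mathsf R$ is a submersion. The direction has $n-1$ parameters. Hence the jets of metrics having a bad direction form a semialgebraic set of codimension at least $n+1$. By Thom's jet transversality theorem, a dense set of metrics avoids it.
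\end{proof}

From now on $g\in\mathcal G$.

\subsection{Families of geodesics}
Fix $y_n$ near the last coordinate of $y_0$. For $\omega=(\xi,v)$ in a small cube $\Pi\subset\R^d\times\R^d$ centered at $0$, consider the geodesic through $(\xi,y_n)$ with tangent $(v,1)$. Near $x_0$ it is a graph $x'=X^0(x_n;\omega)$ over a short interval $J$. We take the support of $\mathfrak a$ small compared with $\Pi$ and $J$. Let $\mathcal X$ be the class of all maps
\[
X(s;\omega)=\sigma^{-1}\big[X^0(s;\omega_0+\sigma\omega)-X^0(s;\omega_0)\big],\qquad (s,\omega)\in J\times[0,1]^{2d},
\]
where $\omega_0+\sigma[0,1]^{2d}\subseteq\Pi$ and $y_n$ may vary. It is closed under further rescalings of this form, and it contains $X^0$ up to a fixed change of variables. Its members have uniformly bounded derivatives and satisfy the following two properties uniformly.

\begin{itemize}
\item[(X1)] If $F(s)=X(s;\omega)-X(s;\tilde\omega)$, then for $s\neq s'$, and in the limit $s'=s$,
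\[
|\omega-\tilde\omega|\lesssim|F(s)|+|\xi-\tilde\xi|,\qquad
|\omega-\tilde\omega|\lesssim|F(s)|+\frac{|F(s')-F(s)|}{|s'-s|}.
\]
\item[(X2)] Given $s_0$, $\omega$ and a $2d\times d$ matrix $W$ with orthonormal columns, there are integers $d\ge a_1\ge a_2\ge\dots\ge0$ with $\sum a_i^2\le n^2$ such that, with $E_q=\sum_i(a_i-q)_+$,
\[
\int_{J'}\big\|\wedge^{d-q}(\partial_\omega X(s;\omega)W)\big\|\,ds\gtrsim|J'|^{1+E_q}
\]
for all $0\le q\le d$ and all intervals $J'\subseteq J$ containing $s_0$.
\end{itemize}

Both are preserved by rescaling, so we check them for $X^0$. Property (X1) holds for small $J$ and $\Pi$ because $x_0$ is not conjugate to $y_0$, and because a Jacobi field is determined by its value and derivative at a point. For (X2), the columns of $\partial_\omega X^0\,W$ are independent normal Jacobi fields, up to a change of frame and of parameter. So the $E_q$-th derivative of its $(d-q)$-th exterior power is nonzero at $s_0$. This persists under small changes of $(s_0,\omega,y_n,W)$, and (X2) follows from compactness and Taylor's theorem.

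Write $\gamma_\omega(s)=(X(s;\omega),s)$. The $\delta$-tube with core $\gamma_\omega$ is
\[
\{(x',s):s\in J,\ |x'-X(s;\omega)|\le\delta\},
\]
and we call $\xi$ its \emph{footpoint}. A family of $\delta$-tubes is \emph{separated} if its footpoints are $\delta$-separated. Section \ref{sec:alg} proves the following inequality.

\begin{proposition}\label{nik}
Let $0<\beta<\beta_n$ and $X\in\mathcal X$. Every separated family $\T$ of $\delta$-tubes satisfies
\[
\int\Big(\sum_{T\in\T}\mathbf 1_T\Big)^{1+1/\beta}\lesssim_\varepsilon\delta^{n-d/\beta-\varepsilon}\,\#\T .
\]
\end{proposition}

\subsection{Polynomial partitioning}
We use the standard facts of semialgebraic geometry with bounds depending only on the complexity: quantifier elimination, cylindrical decomposition, existence of sections, and finiteness of the number of components \cite{BCR}. We also use the following results.

\begin{itemize}
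\item[(P1)] \cite{Won} If $Z\subset\R^n$ is an algebraic set of bounded complexity and dimension at most $j$, and $w\lesssim\rho$, then the part of $N_wZ$ in a ball of radius $\rho$ is covered by $O((\rho/w)^j)$ balls of radius $w$.
\item[(P2)] \cite{GK} Given $D\ge1$ and a finite multiset in $\R^j$, there is a nonzero polynomial $P$ of degree at most $D$ such that each component of $\{P\ne0\}$ contains a fraction $O_j(D^{-j})$ of the multiset.
\item[(P3)] \cite[Theorem A.2]{ST} A semialgebraic subset of $\R^j$ of dimension at most one meets $O(D)$ of these components, with a constant depending only on $j$ and the complexity.
\end{itemize}

\subsection{A polynomial Wolff axiom for generic geodesics}\label{sec:PWA}
The use of a semialgebraic section and its Jacobian in the next proof is due to Katz and Rogers \cite{KR}.

\begin{lemma}\label{PWA}
Let $X\in\mathcal X$, and let $Z$ be an algebraic set of dimension at most $j\le n-1$ and complexity $O(1)$. Let $J'\subseteq J$ be an interval of length $\rho\ge\delta$, and $B$ a ball of radius $O(\rho)$. If $\T$ is a separated family of $\delta$-tubes whose cores satisfy $\gamma_\omega(J')\subseteq B\cap N_{O(\delta)}Z$, then
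\[
\#\T\lessapprox\delta^{-d}(\delta/\rho)^{h_j}.
\]
\end{lemma}

\begin{proof}
Put $c=c_j$. Then $\dim Z\le n-c$, $c\le d/2$ and $h_j\le c/2$. We may assume $c\ge2$, since otherwise $h_j=0$.

\emph{Step 1: an area estimate.} Let $F(s;\xi,v)$ be an $\R^d$-valued polynomial of bounded degree. Let $J''\subseteq J'$ be an interval, and let $w\lesssim\rho$. Let $\mathcal L$ be the set of $(\xi,v)$ in a given cube of side $O(1)$ such that $(F(s;\xi,v),s)\in CB\cap N_wZ$ for all $s\in J''$. Let $\Omega$ be the projection of $\mathcal L$ to $\xi$. Choose a semialgebraic section $v(\xi)$ of bounded complexity, and put $F_s(\xi):=F(s;\xi,v(\xi))$. This map is $C^1$ off a null set. We claim that
\begin{equation}\label{area}
\int_\Omega\int_{J''}\|\wedge^{d-q}DF_s(\xi)\|\,ds\,d\xi\lesssim\rho^{n-q}(w/\rho)^{(c-q)_+},\qquad0\le q\le d .
\end{equation}
Fix one minor, and freeze the $q$ coordinates of $\xi$ that it omits. The minor is the Jacobian of the map that sends $s$ and the other coordinates of $\xi$ to $s$ and the chosen $d-q$ components of $F_s$. Each fiber has $O(1)$ points with nonzero Jacobian, since such points are isolated in the fiber. The image lies in a projection of $CB\cap N_wZ$ to $\R^{n-q}$. By (P1), its measure is bounded by the right side of \eqref{area}. The claim follows from the area formula.

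\emph{Step 2: tangent lines.} Fix $s_0\in J'$. Over $J'$, each core is within $O(\rho^2)$ of its tangent line at $s_0$. Apply \eqref{area} with $F=v+(s-s_0)\xi$, $J''=J'$, $q=0$ and $w=C(\delta+\rho^2)$. Here $\det DF_s$ is a monic polynomial of degree $d$ in $s$, so the inner integral is $\gtrsim\rho^n$. Hence $|\Omega|\lesssim(w/\rho)^c$.

The set $\Omega$ contains a ball of radius $\sim w/\rho$ around the slope of each tangent line. So these slopes are covered by $O((w/\rho)^{c-d})$ balls of radius $w/\rho$. By (X1), the footpoints belonging to one such ball have diameter $O(\rho+w/\rho)=O(w/\rho)$. Therefore
\begin{equation}\label{straight}
\delta^d\#\T\lesssim(\rho+\delta/\rho)^c .
\end{equation}
This proves the lemma if $\rho\le\delta^{1/2}$.

\emph{Step 3: minors.} Suppose $\rho\ge\delta^{1/2}$. At a cost $K^{2d}$, restrict to parameters $\omega$ in a cube of side $1/K$. Let $J''\subseteq J'$ have length $\rho/K$, and fix $s_0\in J''$. On the product of $J''$ and this cube, $X$ is within $\delta^{10n^2}$ in $C^1$ of a Taylor polynomial $F$ of bounded degree. Apply Step 1 with $w=C\delta$. Then $\delta^d\#\T\lessapprox|\Omega|$.

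For almost every $\xi\in\Omega$, let the columns of $W$ be an orthonormal basis of the graph of $Dv(\xi)$, and let $W_1$ be the upper $d\times d$ block of $W$. Then $\partial_\omega F\,W=DF_s\,W_1$ and $\|W_1\|\le1$. So (X2) bounds the inner integral in \eqref{area} from below by a multiple of $(\rho/K)^{1+E_q}$. Only $O(1)$ sequences $(a_i)$ occur. Using the most popular one, we obtain
\begin{equation}\label{minors}
\delta^d\#\T\lessapprox\rho^{d-q-E_q}(\delta/\rho)^{(c-q)_+},\qquad0\le q\le d .
\end{equation}

Put $b:=\max\{d-a_1,c\}$. Since $E_{a_1}=0$, the case $q=a_1$ of \eqref{minors} and the bound \eqref{straight} give
\begin{equation}\label{first}
\delta^d\#\T\lessapprox\rho^b .
\end{equation}
Now take $q=\lfloor c/2\rfloor$. If $a_1\le q$, then $E_q=0$ and \eqref{minors} suffices, because $c-q\ge h_j$. Otherwise, the inequality $(a-q)_+\le a^2/(4q)$ gives
\[
E_q\le a_1-q+\frac{n^2-a_1^2}{4q}.
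\]
The right side decreases for $a_1\ge2q$, and $d-c\ge2q$. So we may replace $a_1$ by $\min\{a_1,d-c\}=d-b$. With $G:=n^2-(d-b)^2=(b+1)(2n-1-b)$, we get
\begin{equation}\label{second}
\delta^d\#\T\lessapprox\rho^{b-G/(4q)}(\delta/\rho)^{c-q}.
\end{equation}
Take the geometric mean of \eqref{first} and \eqref{second}, with weight $4qb/G\le1$ on the latter. The separate powers of $\rho$ cancel, and the exponent of $\delta/\rho$ is
\[
\frac{4q(c-q)\,b}{(b+1)(2n-1-b)}\ge\frac{(c^2-1)\,c}{(c+1)(2n-1-c)}=h_j .\qedhere
\]
\end{proof}

\subsection{An $L^2$ estimate}
Integration by parts in $\tau$ gives
\begin{equation}\label{kernel}
|\cK_z(y)|\lesssim_N\lambda(1+\lambda|\psi(z;y)|)^{-N}.
\end{equation}
In particular, $\|Sf\|_\infty\lesssim\|f\|_\infty$ and $\|Sf\|_\infty^2\lesssim\lambda\|f\|_2^2\lesssim\cN_\delta(f)$.

\begin{lemma}\label{gram}
Let $L=1+\lambda|z-\tilde z|$, and suppose that $|\partial^\alpha b(y')|\lesssim_\alpha L^{|\alpha|/2}$ for all $\alpha$. Then
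\[
\Big|\int\cK_z(y)\overline{\cK_{\tilde z}(y)}\,b(y')\,dy\Big|\lesssim\lambda L^{-d/2}.
\]
If $x_n=\tilde x_n$, the bound is $O_N(\lambda L^{-N})$. Consequently, for each $x_n$,
\begin{equation}\label{flux}
\int|Sf(x',x_n,t)|^2\,dx'\,dt\lesssim\lambda^{-d}\|f\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $L\ge2$. Use the coordinates $y'$ and $u=\lambda\psi(z;y)$. The integral becomes $\lambda$ times an integral in $(u,y',\tau)$ with phase $-\tau(u+(L-1)\Phi)$, where
\[
\Phi:=\frac{\psi(\tilde z;y)-\psi(z;y)}{|\tilde z-z|}.
\]
The amplitude decays rapidly in $u$ and obeys the same derivative bounds in $y'$ as $b$.

Let $(e_x,e_t)$ be the unit vector along $\tilde z-z$. As a function of $y'$, $\Phi$ is $C^2$-close to $e_t-e_x\cdot\nabla_x\dd(x_0,y)$, and $y'\mapsto\nabla_x\dd(x_0,y)$ parametrizes a piece of the unit cosphere. So one of the following holds on the whole support: $|\Phi|\gtrsim1$, or $|\nabla\Phi|\gtrsim1$, or $\nabla^2\Phi$ is uniformly definite. The last case is needed only if $\tilde z-z$ is nearly parallel to the light ray, and hence not if $x_n=\tilde x_n$.

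In the first two cases, integration by parts in $\tau$ or $y'$ gives $O(L^{-N})$. In the third, the region $|\nabla\Phi|\lesssim2^iL^{-1/2}$ has measure $O(2^{id}L^{-d/2})$, and integration by parts on the $i$-th dyadic shell gains $2^{-iN}$. Finally, \eqref{flux} follows from Schur's test applied to $SS^*$.
\end{proof}

\subsection{Wave packet decomposition}\label{sec:packets}
Let $B\subset\R^n$ be a cube near $x_0$ with center $x_B$ and side $\rho=R/\lambda$. Assume that $\rho$ is at most a small constant and that $R\ge K^{20}$. Put
\[
\delta:=R^{-1/2},\qquad w:=\rho\delta=(\lambda\delta)^{-1}.
\]
Our packets are indexed by pairs $T=(y_T,\upsilon_T)$. Here $y_T\in\delta\mathbb Z^n$, and $\upsilon_T$ belongs to a maximal $w$-separated set of unit covectors at $y_T$. Put
\[
T^{(i)}:=\{x\in3B:|\nabla_y\dd(x,y_T)-\upsilon_T|\le iKw\},\qquad T^*:=T^{(\lceil1/\eta\rceil+1)} .
\]
These are tubes around a geodesic through $y_T$. They lie in space, not in spacetime.

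\begin{lemma}\label{packets}
There are a finite set $\T$ of such pairs, functions $f_T$ supported within $O(\delta)$ of $y_T$, and numbers $m_T\ge0$ with the following properties. Write $f_{\T'}:=\sum_{T\in\T'}f_T$.
\begin{itemize}
\item[(a)] On $2B\times\R$, $Sf-Sf_\T$ is negligible, and $Sf_T(x,t)$ is negligible unless $x\in T^{(1)}$.
\item[(b)] For $\T'\subseteq\T$ we have $\|f_{\T'}\|_2^2\lesssim\sum_{\T'}m_T$. For each $y$, $\sum_{T:y_T=y}m_T$ is bounded by a constant times the integral of $|f|^2$ over the ball $B(y,C\delta)$. In particular, $\cN_\delta(f_{\T'})\lesssim\cN_\delta(f)$.
\item[(c)] $\|Sf_T\|_\infty^2\lesssim\lambda\delta^dm_T$.
\end{itemize}
\end{lemma}

\begin{proof}
Split $f$ by a smooth partition of unity at scale $\delta$. Expand each piece in a Fourier series on a cube of side $O(\delta)$ in the coordinates $\tilde y=(y',\dd(x_B,y))$, and multiply each term by a smooth cutoff at scale $\delta$.

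The term with frequency $\lambda\upsilon$ produces the phase $\lambda(\upsilon\cdot\tilde y-\tau\dd(x,y))$. For $x\in2B$, its $\tilde y$-derivatives of order at least two are $O(\lambda\rho)=O(\delta^{-2})$. Integration by parts therefore gains any power of $1+|\upsilon-\tau\nabla_{\tilde y}\dd(x,y_T)|/w$. Discard the terms for which this quantity exceeds $K^{1/2}$ for all $x\in2B$ and all relevant $\tau$. Group the others according to the $\upsilon_T$ nearest to the direction of $\upsilon$. This gives (a).

Let $m_T$ be $\delta^n$ times the sum of the squared moduli of the coefficients in the group. Then (b) is Parseval's identity, and (c) follows from \eqref{kernel} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Refined decoupling}
Put $p_0:=2+4/d$. We use the cone decoupling theorem of Bourgain and Demeter \cite[Theorem 1.2]{BD} in the following form. Let $\mathsf Q$ be a positive definite quadratic form on $\R^d$ with eigenvalues $\sim1$. Consider boundedly overlapping balls $\theta$ of radius $O(1/K)$ in a bounded part of $\R^d$. If each $\widehat{F_\theta}$ is supported in the $O(K^{-2})$-neighborhood of $\{\tau(1,\zeta,\mathsf Q(\zeta)):\tau\sim1,\ \zeta\in\theta\}$, then
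\begin{equation}\label{BD}
\Big\|\sum_\theta F_\theta\Big\|_{p_0}\lesssim_\varepsilon K^\varepsilon\Big(\sum_\theta\|F_\theta\|_{p_0}^2\Big)^{1/2}.
\end{equation}
The next lemma is a version of refined decoupling \cite{GIOW,GHLW}. We include a proof because our packets are not the usual ones.

\begin{lemma}\label{refined}
Let $\T'\subseteq\T$, with $m_T\le m_0$ for $T\in\T'$. Suppose that each point of $Y\subseteq B$ lies in at most $\mu$ of the tubes $T^*$, $T\in\T'$. Then
\[
\int_{Y\times\R}|Sf_{\T'}|^{p_0}\lessapprox\lambda^{-n}\|f\|_2^2\,(\mu\lambda m_0)^{2/d}.
\]
\end{lemma}

\begin{proof}
We may assume $\mu\ge1$. Let $\chi_B(x)$ be a smooth cutoff equal to $1$ on $B$ and supported in $2B$. Use nested grids of cubes $\nu\subset\R^n$ with sides $K^{-3},K^{-4},\dots$. Let $\T_\nu$ consist of the $T\in\T'$ with $y_T\in\nu$, and put
\[
u_\nu:=\chi_BSf_{\T_\nu},\qquad\mu_\nu^{(i)}(x):=\max\big\{1,\#\{T\in\T_\nu:x\in T^{(i)}\}\big\}.
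\]
We claim that if $\nu$ has side $\sigma\ge K^3\delta$ and $i\ge1$, then
\begin{equation}\label{step}
\int|u_\nu|^{p_0}\big(\mu_\nu^{(i+1)}\big)^{-2/d}\lesssim K^\eta\sum_{\nu'}\int|u_{\nu'}|^{p_0}\big(\mu_{\nu'}^{(i)}\big)^{-2/d},
\end{equation}
where $\nu'$ runs over the children of $\nu$.

Write $x=\exp(r\vartheta)$ with $|\vartheta|=1$, and $y=\exp\zeta$, using the exponential map at the center of $\nu$. Then
\[
\dd(x,y)=r-\vartheta\cdot\zeta+\tfrac12H_{r,\vartheta}(\zeta,\zeta)+O(|\zeta|^3).
\]
The Hessian $H_{r,\vartheta}$ annihilates $\vartheta$. On $\vartheta^\perp$ it equals $Y_1(r)^{-1}Y_0(r)$ in the notation of Lemma \ref{generic}, so $-\partial_rH=(Y_1^TY_1)^{-1}$ is positive definite there.

Put $L:=K^3/(\lambda\sigma^2)$, so that $L\le K^{-3}\rho$ and $\sigma L\le w$. Cover the support of $u_\nu$ by boundedly overlapping boxes
\[
|(t-r)-(t_1-r_1)|\le\sigma^2L,\qquad|\vartheta-\vartheta_1|\le\sigma L,\qquad|r-r_1|\le L .
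\]
Fix one box, with center $z_1$ and smooth cutoff $\chi$. Let $\perp$ denote projection to $\vartheta_1^\perp$, and use the coordinates
\[
\mathbf z:=\Big(\frac{(t-r)-(t_1-r_1)}{\sigma^2L},\ \frac{\vartheta^\perp}{\sigma L},\ \frac{r-r_1}L\Big).
\]
For $|\zeta|\lesssim\sigma$, put $\bar\zeta:=\zeta^\perp/\sigma$ and $\mathsf Q:=-\frac12\partial_rH_{r_1,\vartheta_1}$. Taylor expansion gives
\[
\lambda\big(\psi(z;y)-\psi(z_1;y)\big)=K^3\,\mathbf z\cdot\big(1,\bar\zeta,\mathsf Q(\bar\zeta)\big)+O\big(K^3(\sigma+L)\big).
\]
The error and all its $\mathbf z$-derivatives are $O(1)$. Hence, up to a negligible term, the Fourier transform of $\chi u_{\nu'}$ in the variable $K^3\mathbf z$ is supported as in \eqref{BD}. The ball $\theta$ is centered at the value of $\bar\zeta$ at the center of $\nu'$. By \eqref{kernel}, only the $\nu'$ within $O(\sigma/K)$ of the hypersurface $\{\psi(z_1;\cdot)=0\}$ contribute. Its normal is close to $\vartheta_1$, so the corresponding balls overlap boundedly. Thus \eqref{BD} applies to $\chi u_\nu=\sum\chi u_{\nu'}$.

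Let $n_{\nu'}$ be the number of $T\in\T_{\nu'}$ such that $T^{(i)}\times\R$ meets the support of $\chi$. Terms with $n_{\nu'}=0$ are negligible. For the others, \eqref{BD} and H\"older's inequality give
\[
\|\chi u_\nu\|_{p_0}^{p_0}\lesssim K^\eta\Big(\sum n_{\nu'}\Big)^{2/d}\sum n_{\nu'}^{-2/d}\|\chi u_{\nu'}\|_{p_0}^{p_0}.
\]
For $T\in\T_\nu$, the covector $\nabla_y\dd(x,y_T)$ varies by $O(\sigma L)=O(w)$ on the support of $\chi$. So on this support $\sum n_{\nu'}\le\mu_\nu^{(i+1)}$, and $\mu_{\nu'}^{(i)}\le n_{\nu'}$ whenever $n_{\nu'}\ge1$. Summing over the boxes proves \eqref{step}.

Now pass to the cubes of side $K^{-3}$ by the triangle inequality. Then iterate \eqref{step}, at most $1/\eta$ times, until the side is less than $K^3\delta$. We get
\[
\int_{Y\times\R}|Sf_{\T'}|^{p_0}\lessapprox\mu^{2/d}\sum_\nu\|u_\nu\|_\infty^{4/d}\|u_\nu\|_2^2 .
\]
At each point only $K^{O(1)}$ packets from $\T_\nu$ matter, so $\|u_\nu\|_\infty^2\lessapprox\lambda\delta^dm_0$. By \eqref{flux}, $\sum_\nu\|u_\nu\|_2^2\lesssim\rho\lambda^{-d}\|f\|_2^2$. Since $\rho\lambda^{-d}=\lambda^{-n}\delta^{-2}$, the lemma follows.
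\end{proof}

\section{Finding polynomial structure}\label{sec:alg}
This section proves Proposition \ref{nik}. Fix $k$ with $\beta<\beta(n,k)$. In particular,
\begin{equation}\label{kcond}
k-2<d-\beta .
\end{equation}

\subsection{Reduction to a broad estimate}
Partition the footpoint cube $[0,1]^d$ into cubes $\kappa$ of side $1/K$.

\begin{proposition}\label{broad}
Let $\T$ be a separated family of $\delta$-tubes, and let $\cP$ be a $\delta$-separated set of points. Suppose that each $x\in\cP$ is assigned a set $\T(x)\subseteq\T$ of at least $\mu$ tubes containing $x$, of which at most $4\mu K^{\beta-d}$ have footpoint in any one $\kappa$. Put $\ell:=\mu\#\cP/\#\T$. Then
\[
\mu\,\ell^\beta\lessapprox\delta^{-d}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{nik}, assuming Proposition \ref{broad}]
Put $N:=\sum_T\mathbf 1_T$. Let $\mathcal M(\delta)$ be the best constant, over all $X\in\mathcal X$, in
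\[
\int N^{1+1/\beta}\le\mathcal M(\delta)\,\delta^{n-d/\beta}\#\T .
\]
Let $N_\kappa$ count the tubes with footpoint in $\kappa$. Call $\kappa$ \emph{heavy} at $x$ if $N_\kappa(x)>K^{\beta-d}N(x)$.

If the heavy cubes account for at least half of $N(x)$, then
\[
N(x)^{1+1/\beta}\le2K^{d/\beta-1}\sum_\kappa N_\kappa(x)^{1+1/\beta}.
\]
By (X1), the tubes counted by $N_\kappa(x)$ have parameters in $O(1)$ of the $K^{2d}$ subcubes of $[0,1]^{2d}$ of side $1/K$. Rescaling a subcube gives a separated family of $K\delta$-tubes for another member of $\mathcal X$, and multiplies volumes by $K^d$. So these points contribute $O(\mathcal M(K\delta)\delta^{n-d/\beta}\#\T)$.

Among the remaining points, take those with $2\mu\le N(x)<4\mu$, for each of the $O(\log\delta^{-1})$ dyadic values of $\mu$. Let $\cP$ be a maximal $\delta$-separated subset, and let $\T(x)$ consist of the tubes through $x$ whose cubes are not heavy. The contribution is at most a constant times
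\[
\delta^n\#\cP\,\mu^{1+1/\beta}=\delta^n\#\T\,(\mu\ell^\beta)^{1/\beta}\lessapprox\delta^{n-d/\beta}\#\T .
\]
Hence $\mathcal M(\delta)\lesssim\mathcal M(K\delta)+\delta^{-O(\eta)}$. After $O(\log\log\delta^{-1})$ iterations the scale is $\sim1$. So $\mathcal M(\delta)\lesssim\delta^{-O(\eta)}$, and $\eta$ is arbitrary.
\end{proof}

In proving Proposition \ref{broad} we may assume $\ell\ge1$, because $\mu\le\#\T\lesssim\delta^{-d}$.

\subsection{Algorithm 1}
We use nested grids of cubes with sides $|J|K^{-i}$, whose last coordinates subdivide $J$. A \emph{state of dimension $j$} consists of:
\begin{itemize}
\item an algebraic set $Z$ of dimension at most $j$ and complexity $O(1)$;
\item a grid cube $B$, of side $\rho\ge\delta$;
\item a nonempty set $\cP'\subseteq\cP\cap B\cap N_{C_j\delta}Z$, where $C_j=1+5(n-j)$;
\item for each $x\in\cP'$, a set $\T'(x)\subseteq\T(x)$ with $\#\T'(x)\gtrsim\mu$.
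\end{itemize}
Put $\T':=\bigcup_x\T'(x)$. The \emph{density} of the state is $\ell':=\mu\#\cP'/\#\T'$. A tube contains $O(\rho/\delta)$ points of $\cP'$, so
\begin{equation}\label{trivial}
\mu\lesssim\#\T',\qquad\ell'\lesssim\min\{\rho/\delta,\#\cP'\}.
\end{equation}
We always have $\rho\le|J|/K$. Over such a cube each core is within $\delta$ of a polynomial curve $\gamma$ of degree $O(1/\eta)$, and we work with these curves.

\medskip\noindent\underline{Input.} A state of dimension $j\ge2$.

\medskip\noindent\underline{Output.} A number $\Delta\ge1$ and a new state, with
\begin{equation}\label{output}
\ell'_{\rm out}\gtrapprox\Delta^{-1}\ell'_{\rm in},\qquad\#\T'_{\rm out}\lessapprox\Delta^{1-j}\#\T'_{\rm in}.
\end{equation}
The new state is of one of two types.
\begin{itemize}
\item[{[tiny]}] Its side is less than $K^2\delta$.
\item[{[tang]}] It has dimension $j-1$ and side at least $K\delta$. Over the last-coordinate interval of its cube, all its cores lie within $O(\delta)$ of its algebraic set.
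\end{itemize}

\medskip\noindent\underline{Recursion step.} If $\rho<K^2\delta$, stop with [tiny]. Otherwise, choose for each $x\in\cP'$ a point $x^*\in Z$ with $|x-x^*|\le C_j\delta$. Choose a linear map $\pi:\R^n\to\R^j$ with finite fibers on $Z$; a generic one will do. Apply (P2) to the multiset of the points $\pi(x^*)$, with a large constant $D$ to be fixed below. The set $Y:=Z\cap\{P\circ\pi=0\}$ has dimension at most $j-1$. Call $x$ a \emph{wall point} if $x\in N_{C_{j-1}\delta}Y$. Assign every other $x$ to the component of $\{P\neq0\}$ that contains $\pi(x^*)$, which we call its cell.

\medskip\noindent\textbf{Cellular case.} Suppose that at least half of $\cP'$ is assigned to cells.

A tube contains points of only $O(D)$ cells. To see this, consider the semialgebraic family
\[
Z_s:=Z\cap\overline B\big(\gamma(s),(C_j+2)\delta\big).
\]
By cylindrical decomposition, there is a semialgebraic set $\Gamma$ of dimension at most one that meets every component of every $Z_s$. Its complexity is bounded independently of $D$. If $x$ is in the tube and is not a wall point, then $Z_{x_n}$ contains $x^*$ and misses $Y$. So the component of $x^*$ in $Z_{x_n}$ projects into a single cell, and this cell meets $\pi(\Gamma)$. Now apply (P3).

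Each cell $O$ defines a state $(\cP_O,\T_O)$, with $Z$, $B$ and the sets $\T'(x)$ unchanged. We have
\[
\sum_O\#\cP_O\ge\tfrac12\#\cP',\qquad\sum_O\#\T_O\le CD\#\T',\qquad\#\cP_O\le CD^{-j}\#\cP',
\]
with $C$ independent of $D$. Pass to the cell of largest density. Its density is at least $\ell'/(2CD)$, and therefore $\#\T_O\le2C^2D^{1-j}\#\T'$. Fix $D$ so large that $2C^2\le D^\eta$, and repeat the recursion step.

\medskip\noindent\textbf{Algebraic case.} Otherwise, keep only the wall points. Divide $B$ into cubes $B'$ of side $\rho/K$. Call a tube \emph{tangent} for $B'$ if $\gamma(s)\in N_{(C_{j-1}+2)\delta}Y$ for all $s$ in the last-coordinate interval of $B'$, and \emph{transverse} otherwise.

The set of $s$ satisfying this condition is a union of $O(1)$ intervals, and it contains $x_n$ for each wall point $x$ of the tube. So a tube is transverse for only $O(1)$ of the cubes in which it has a wall point. In total it meets $O(K)$ cubes.

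For each wall point $x\in B'$, replace $\T'(x)$ by the larger of its tangent and transverse parts for $B'$. Keep the points that have the more popular of these two types. Then pass to the cube $B'$ of largest density. The number of tubes does not increase.
\begin{itemize}
\item In the transverse subcase the new density is $\gtrsim\ell'$. Keep $Z$ and repeat the recursion step.
\item In the tangent subcase the new density is $\gtrsim\ell'/K$. Replace $Z$ by $Y$ and stop with [tang].
\end{itemize}

\medskip\noindent\textbf{Summary.} Each algebraic step divides $\rho$ by $K$. So there are at most $1/\eta$ of them, even over all runs of the algorithm, and the bound $\#\T'(x)\gtrsim\mu$ persists. Suppose there are $i$ cellular steps, and put $\Delta:=D^i$. Each divides the number of points by at least $D^{1/2}$, so the algorithm stops and $\Delta\le(\#\cP)^2\lesssim\delta^{-2n}$. The constants lost in these steps total at most $\Delta^\eta\lessapprox1$. This proves \eqref{output}.

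\begin{lemma}\label{notang}
If $j=k$, the outcome is \textup{[tiny]}.
\end{lemma}

\begin{proof}
Suppose the outcome is [tang], with side $\rho\ge K\delta$ and algebraic set $Y$ of dimension at most $k-1$. Fix a point $x$ of the new state. Let $J'$ be the part of the interval of its cube at distance at least $\rho/4$ from $x_n$.

By (X1), tubes in $\T'(x)$ with $C/K$-separated footpoints have cores whose $\rho/K$-neighborhoods over $J'$ are disjoint. Each of these neighborhoods has volume $\gtrsim\rho^nK^{-d}$. They lie in $N_{O(\rho/K)}Y$ and in a ball of radius $O(\rho)$, so by (P1) their total volume is $O(\rho^nK^{k-1-n})$. Hence the footpoints of $\T'(x)$ occupy $O(K^{k-2})$ cubes $\kappa$. It follows that $\mu\lesssim K^{k-2+\beta-d}\mu$, which contradicts \eqref{kcond}.
\end{proof}

\subsection{Algorithm 2}
\noindent\underline{Initialization.} Take $Z=\R^n$ and the cube of side $|J|/K$ of largest density. Each tube meets $O(K)$ such cubes, so this state has density $\gtrsim\ell/K$.

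\medskip\noindent\underline{Recursion.} Apply Algorithm 1 for $j=n,n-1,\dots$, using each [tang] output as the next input. By Lemma \ref{notang}, we reach [tiny] at some level $m\ge k$. For $m\le j\le n$, let $\T_j$ and $\rho_j$ be the tubes and the side of the input at level $j$, and let $\Delta_j$ be the number returned. Put $\Delta_j:=1$ for $j<m$, and define
\[
\ell_j:=\max\Big\{1,\ \ell\prod_{i>j}\Delta_i^{-1}\Big\}.
\]
Thus $\ell_n=\ell$ and $\Delta_j\ge\ell_j/\ell_{j-1}$.

\medskip\noindent\underline{Properties.} By \eqref{output}, the input at level $j$ has density $\gtrapprox\ell\prod_{i>j}\Delta_i^{-1}$. The terminal state has $O(K^{2n})$ points. So \eqref{trivial} gives
\begin{equation}\label{prop1}
\ell_j\lessapprox\rho_j/\delta\quad(m\le j\le n),\qquad\ell_j\lessapprox1\quad(j<m).
\end{equation}
Tracing the terminal family back to level $j\ge m$, we obtain from \eqref{trivial} and \eqref{output}
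\begin{equation}\label{prop2}
\mu\lessapprox\#\T_j\prod_{i=m}^j\Big(\frac{\ell_{i-1}}{\ell_i}\Big)^{i-1}\lessapprox\#\T_j\,\ell_j^{1-j}\prod_{i=k}^{j-1}\ell_i .
\end{equation}

\subsection{The broad estimate}
For $m\le j<n$, the input at level $j$ is a [tang] output. So Lemma \ref{PWA} and \eqref{prop1} give $\#\T_j\lessapprox\delta^{-d}\ell_j^{-h_j}$. This also holds for $j=n$, where $h_n=0$. Put
\[
F_j:=\delta^{-d}\mu^{-1}\prod_{i=k}^{j-1}\ell_i .
\]
Then \eqref{prop2} yields
\[
\ell_j^{\,j-1+h_j}\lessapprox F_j,\qquad k\le j\le n .
\]
For $j<m$ this is immediate from \eqref{prop1} and $\mu\lesssim\delta^{-d}$. It follows that
\[
F_{j+1}=F_j\ell_j\lessapprox F_j^{(j+h_j)/(j-1+h_j)}\quad(k\le j<n),\qquad\ell^d\lessapprox F_n .
\]
Chaining these inequalities and using $\ell\ge1$ gives $\ell^{\beta(n,k)}\lessapprox F_k=\delta^{-d}/\mu$. This proves Proposition \ref{broad}.

\section{Completing the proof}\label{sec:proof}
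\subsection{The local estimate}\label{sec:local}
We prove Proposition \ref{local}. Let $\mathcal Q(R)$ be the best constant in it, with $\lambda^{\varepsilon-n}$ replaced by $\lambda^{-n}$. We may assume that $\rho=R/\lambda$ is at most a small constant. If $R\le K^{20}$, then \eqref{flux} and the bound $\|Sf\|_\infty^2\lesssim\cN_\delta(f)$ give $\mathcal Q(R)\lessapprox1$. For larger $R$ we shall show that
\begin{equation}\label{recursion}
\mathcal Q(R)\lesssim(\log\lambda)^{O(1)}\mathcal Q(R/K)+\lambda^{O(\eta)} .
\end{equation}
Iterating this at most $1/\eta$ times proves the proposition.

Apply Lemma \ref{packets}. Losing a power of $\log\lambda$, we may keep only packets with $m_T\sim m_0$ for a single $m_0$. Put $u:=Sf_\T$. Divide $B$ into cubes $B'$ of side $\rho/K$, and these into cubes $Q$ of side $\sim w$. With another logarithmic loss, restrict to a family $\cY$ of cubes $Q$ on which the integrals $\int_{Q\times\R}|u|^p$ are comparable.

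Let $\ell(T)$ be the number of cubes of $\cY$ that meet $T^*$. Say that $T$ is \emph{related} to $B'$ if more than half of these cubes lie in $3B'$. Each $T$ is related to $O(1)$ cubes $B'$. For dyadic $\ell\ge1$, let $\T_\ell$ consist of the $T$ with $\ell\le\ell(T)<2\ell$. Let $f_{B'}$ be the sum of the packets related to $B'$, and $f_{B',\ell}$ the sum of the unrelated packets in $\T_\ell$. For $Q\in\cY$ inside $B'$,
\[
u=Sf_{B'}+\sum_\ell Sf_{B',\ell}\quad\text{on }Q\times\R .
\]
There are $O(\log\lambda)$ terms. So there is $\cY'\subseteq\cY$, with $\#\cY'\gtrsim\#\cY/\log\lambda$, on whose cubes the term with one fixed label has the largest $L^p(Q\times\R)$ norm. It suffices to estimate this term over $\cY'$, or over any half of $\cY'$.

\medskip\noindent\textbf{The related term.} By Lemma \ref{packets}(b),
\[
\sum_{B'}\|f_{B'}\|_2^2\lesssim\|f\|_2^2,\qquad\cN_{K^{1/2}\delta}(f_{B'})\lesssim\cN_\delta(f).
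\]
Applying the definition of $\mathcal Q(R/K)$ on each $B'$ gives the first term in \eqref{recursion}.

\medskip\noindent\textbf{The term with label $\ell$.} Let $N$ be the largest number of $T\in\T_\ell$ with a common value of $y_T'$. Then
\begin{equation}\label{column}
\#\T_\ell\lesssim N\delta^{-d},\qquad N\lambda m_0\lesssim\delta^d\cN_\delta(f).
\end{equation}
For $Q\subset B'$, let $\mu(Q)$ be the number of $T\in\T_\ell$ unrelated to $B'$ for which $T^*$ meets $Q$. We have $\sum_{Q\in\cY}\mu(Q)\le2\ell\#\T_\ell$. So after discarding at most half of $\cY'$,
\begin{equation}\label{average}
\mu:=\max_{Q\in\cY'}\mu(Q)\lessapprox\ell\#\T_\ell/\#\cY .
\end{equation}
We bound $\mu$ in two ways.

First, take $Q$ with $\mu(Q)=\mu$. Each of its $\mu$ tubes meets at least $\ell/2$ cubes of $\cY$ at distance at least $\rho/K$ from $Q$. A geodesic passing within $O(Kw)$ of $Q$ and of one such cube is determined up to $O(K^2\delta)$. So for a given pair of cubes, there are $\lessapprox\delta^{-1}$ choices of $y_T$, and for each of them $\lessapprox1$ choices of $\upsilon_T$. Hence $\mu\ell\lessapprox\delta^{-1}\#\cY$. With \eqref{column} and \eqref{average}, this gives
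\begin{equation}\label{bush}
\mu^2\lessapprox N\delta^{-d-1}.
\end{equation}

Second, split $\T_\ell$ into $O(N/\delta)$ families, in each of which the last coordinate $y_n$ of $y_T$ is constant and the points $y_T'$ are distinct. Let $\T''$ be the largest family, and let $\mu''(Q)$ count its tubes $T^*$ that meet $Q$. Replace each $T\in\T''$ by $\sim\rho^{-d}$ geodesics through one point of $T^*\cap B$, with footpoints on the same hyperplane forming a $w$-separated set within $\delta/4$ of $y_T'$. The $O(Kw)$-tube around each new geodesic contains every $Q$ that meets $T^*$. These tubes split into $K^{O(1)}$ separated families, so Proposition \ref{nik} gives
\[
w^n\sum_Q\big(\rho^{-d}\mu''(Q)\big)^{1+1/\beta}\lessapprox w^{n-d/\beta}\rho^{-d}\#\T''.
\]
That is, $\sum_Q\mu''(Q)^{1+1/\beta}\lessapprox\delta^{-d/\beta}\#\T''$. Since $\sum_{Q\in\cY}\mu''(Q)\ge\ell\#\T''$, H\"older's inequality yields $\ell\#\T''/\#\cY\lessapprox\delta^{-d}\ell^{-\beta}$. By \eqref{average},
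\begin{equation}\label{kakeya}
\mu\lessapprox N\delta^{-d-1}\ell^{-\beta}.
\end{equation}

Put $\Theta:=\min\{\delta^{d/2},\ell^{-\beta}\}$. As $N\ge1$, the bounds \eqref{column}, \eqref{bush} and \eqref{kakeya} give $\mu\lambda m_0\lessapprox\Theta R^{1/2}\cN_\delta(f)$. Let $Y$ be the union of $\cY'$, and let $F$ equal $Sf_{B',\ell}$ on $B'\times\R$. Applying Lemma \ref{refined} for each of the $K^n$ cubes $B'$, we get
\[
\int_{Y\times\R}|F|^{p_0}\lessapprox\lambda^{-n}\|f\|_2^2\,\big(\Theta R^{1/2}\cN_\delta(f)\big)^{2/d}.
\]
On the other hand, apply \eqref{flux} on each $Q$ to the packets that meet it. Each packet is used at most $2\ell$ times, so
\[
\int_{Y\times\R}|F|^2\lesssim w\lambda^{-d}\ell\,\|f\|_2^2=\lambda^{-n}\frac\ell\delta\,\|f\|_2^2\le\lambda^{-n}\Theta^{-1/\beta-2/d}\|f\|_2^2 .
\]
Apply H\"older's inequality with weight $\frac{2\beta+d}{4\beta+d}$ on the first integral. The resulting exponent is $p_\beta$, and the powers of $\Theta$ cancel. This gives the second term in \eqref{recursion}, and proves Proposition \ref{local}.

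\subsection{From the local estimate to Theorem \ref{main}}\label{sec:global}
The argument below is related to the $\varepsilon$-removal lemma of Tao \cite{T} and to the use of $L^1$ and $L^2$ bounds by Heo, Nazarov and Seeger \cite{HNS}. A superlevel set of $Sf$ is sparse above a scale determined by its height, so we pay the loss in Proposition \ref{local} only at that scale.

Fix $\beta<\beta_n$, and put $p=p_\beta$ and $\tilde p:=2+\frac{d-1}{d-4}(p-2)$. Normalize $\mathfrak a$ so that $\|Sf\|_\infty\le\|f\|_\infty$.

\begin{lemma}\label{level}
Let $|f|\le1$ and $\lambda^{-O(1)}\le\alpha\le1$. Then $\cE:=\{|Sf|>\alpha\}$ satisfies
\[
|\cE|\lessapprox\lambda^{-n}\alpha^{-\tilde p}\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\bB$ be a cube in $\R^{n+1}$ of side $s/\lambda$, with $s\ge1$. By \eqref{kernel}, $Sf$ on $\bB$ depends essentially only on the values of $f$ in a shell of thickness $O(Ks/\lambda)$. So \eqref{flux} gives
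\begin{equation}\label{sparse}
|\cE\cap\bB|\lessapprox\alpha^{-2}s^2\lambda^{-n-1}.
\end{equation}

Put $R:=\min\{\alpha^{-4/(d-4)},\lambda\}$, $\delta:=R^{-1/2}$ and $\rho:=R/\lambda$. Partition spacetime into cubes $\bB$ of side $\rho$, and define
\[
G_\bB(y):=\int_{\cE\cap\bB}\frac{\overline{Sf(z)}}{|Sf(z)|}\,\cK_z(y)\,dz,\qquad\text{so that}\quad\int G_\bB f\ge\alpha|\cE\cap\bB| .
\]
Let $\{\varphi_\kappa(y')\}$ be a smooth partition of unity adapted to the grid of cubes $\kappa\subset\R^d$ of side $\delta$. Given any function $F$, sort the columns $\kappa\times\R$ by the dyadic size of the $L^2$ norm of $F$ on them. Proposition \ref{local} then gives
\[
\int_\bB|SF|^p\lessapprox\lambda^{-n}(\lambda\delta^{-n})^{p/2-1}\sum_\kappa\|F\|_{L^2(\kappa\times\R)}^p .
\]
By duality, the numbers $g_\kappa:=\|\varphi_\kappa G_\bB\|_2$ satisfy
\[
\sum_\kappa g_\kappa^{p'}\le A^{p'-1}|\cE\cap\bB|,\qquad A\lessapprox\lambda^{-n}(\lambda\delta^{-n})^{p/2-1}.
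\]
Outside a shell of thickness $O(K\rho)$ we have $|G_\bB|\lesssim_N\lambda^{-N}|\cE\cap\bB|$. Up to this error, $\|\varphi_\kappa G_\bB\|_1\le v_0g_\kappa$, where $v_0^2\sim K\rho\delta^d$.

Put $h:=A(4v_0/\alpha)^{p-1}$, and let $\chi_\bB$ be the sum of the $\varphi_\kappa$ with $g_\kappa\le h$. Since $(p-1)(p'-1)=1$,
\[
v_0\sum_{g_\kappa>h}g_\kappa\le\frac\alpha4|\cE\cap\bB|,\qquad
\sum_{g_\kappa\le h}g_\kappa^2\le A\Big(\frac{4v_0}\alpha\Big)^{p-2}|\cE\cap\bB| .
\]
The first bound gives $\|(1-\chi_\bB)G_\bB\|_1\le\frac\alpha2|\cE\cap\bB|$. As $|f|\le1$, we deduce
\begin{equation}\label{dual}
\alpha|\cE|\le2\|f\|_2\Big\|\sum_\bB\chi_\bB G_\bB\Big\|_2 .
\end{equation}
The second bound and $\lambda\delta^{-n}v_0^2\sim KR^{3/2}$ give
\[
\sum_\bB\|\chi_\bB G_\bB\|_2^2\lessapprox\lambda^{-n}R^{3(p-2)/4}\alpha^{2-p}|\cE|\le\lambda^{-n}\alpha^{2-\tilde p}|\cE| .
\]

Expand the square of the last norm in \eqref{dual}. The preceding bound controls pairs of equal or adjacent cubes. If $R=\lambda$ there are only $O(1)$ cubes, and it controls all pairs. Otherwise, for nonadjacent cubes we have $\lambda|z-\tilde z|\ge R$, so Lemma \ref{gram} applies with $b=\chi_\bB\chi_{\tilde\bB}$. By \eqref{sparse}, the total contribution of these pairs is
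\[
\lessapprox|\cE|\sum_{\substack{s\ge R\\ s\ \mathrm{dyadic}}}\lambda s^{-d/2}\cdot\alpha^{-2}s^2\lambda^{-n-1}
\lesssim\lambda^{-n}\alpha^{-2}R^{2-d/2}|\cE|=\lambda^{-n}|\cE| .
\]
Substituting both bounds into \eqref{dual} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $\mathcal G$ is open and dense by Lemma \ref{generic}. Let $|f|\le1$. Sum Lemma \ref{level} over dyadic $\alpha\ge\lambda^{-C}$, and use \eqref{flux} where $|Sf|\le\lambda^{-C}$. For large $C$ this gives
\[
\|Sf\|_{\tilde p}^{\tilde p}\lessapprox\lambda^{-n}\|f\|_2^2 .
\]
If $\|f\|_{\tilde p}=1$, apply this to each dyadic level set of $|f|$ between $\lambda^{-C}$ and $\lambda^C$. The other levels are harmless by \eqref{kernel}. We obtain \eqref{goal} at the exponent $\tilde p$. Interpolation with the $L^\infty$ bound gives \eqref{goal} at all larger exponents. Finally, $\tilde p$ decreases to $p(n)$ as $\beta$ increases to $\beta_n$.
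\end{proof}

\subsection{The asymptotic exponent}
We prove Corollary \ref{asymp}. We have $h_j=nh(j/n)+O(1)$, where $h(t)=(1-t)^2/(1+t)$ for $t\ge\frac12$ and $h(t)=\frac16$ for $t\le\frac12$. Put
\[
\mathcal I:=\int_{1/2}^1\frac{dt}{t+h(t)}=\int_{1/2}^1\frac{(1+t)\,dt}{2t^2-t+1}
=\frac{\log2}4+\frac5{2\sqrt7}\arctan\frac{\sqrt7}5=0.63317\ldots
\]
For $k=\theta n+O(1)$ with $0<\theta\le\frac12$,
\[
\prod_{j=k}^{n-1}\frac{j-1+h_j}{j+h_j}=\exp\Big(-\int_\theta^1\frac{dt}{t+h(t)}\Big)+O(n^{-1})
=\frac32\Big(\theta+\frac16\Big)e^{-\mathcal I}+O(n^{-1}).
\]
The first entry in $\beta(n,k)$ increases with $k$, and the second decreases. They balance when the last main term equals $1-\theta$. Hence
\[
\beta_n=bn+O(1),\qquad b=\frac7{4e^{\mathcal I}+6}=0.5172\ldots
\]
Therefore $p(n)=2+\Lambda/n+O(n^{-2})$, with $\Lambda=4(2b+1)/(4b+1)=2.6517\ldots$.

\subsection{A necessary condition}
We prove Proposition \ref{lower}, adapting the examples of \cite{MS,S3}. Use normal coordinates at a point of $M$. Put $a:=\lfloor d/2\rfloor$ and $U:=\R^a\times\{0\}\subset\R^d$. For $v,\xi\in U$, let $\gamma_{v,\xi}$ be the unit speed geodesic starting at $(v,0)$ in the direction $(\xi,1)$. The Christoffel symbols are $O(|x|)$. So if $|v|,|s|\le\rho$ and $|\xi|\le1$, then $\gamma_{v,\xi}(s)$ lies within $O(\rho^3)$ of $U\times\R$.

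Differentiating in $(v,\xi)$ at the origin gives $2a$ independent normal Jacobi fields. Complete them to a matrix $V$ as in Definition \ref{defG}. The zeros of $\det V$ have finite order, so $V(-s_0)$ is invertible for some $s_0$ in the interior of $I$. Thus $(v,\xi,s)\mapsto\gamma_{v,\xi}(-s)$ is an embedding near $(0,0,s_0)$.

Let $\rho=\lambda^{-1/6}$. Take $\sim\rho^{-5a-3}$ triples $(v,\xi,s)$ that are $C\rho^3$-separated, with $|v|\le\rho$ and $(\xi,s)$ near $(0,s_0)$. To each attach a coherent state of height one and frequency $\sim\lambda$, supported in the ball of radius $\lambda^{-1/2}=\rho^3$ about $\gamma_{v,\xi}(-s)$ and moving along this geodesic. By the standard propagation of coherent states, its $L^2$ mass at time $t$ is concentrated within $\lambda^{\varepsilon-1/2}$ of $\gamma_{v,\xi}(t-s)$.

Let $f$ be a sum of these states with signs. Their supports are disjoint, so $\|f\|_p^p\sim\mathfrak m:=\rho^{3d-5a}$. Each state spends a time $\sim\rho$ in the set $\mathcal U$ of points $x$ with $|x|\lesssim\rho$ that lie within $O(\lambda^\varepsilon\rho^3)$ of $U\times\R$. We have $|\mathcal U|\lesssim\lambda^{O(\varepsilon)}\rho^{1+3d-2a}$. Averaging over the signs, we find a choice for which $u=e^{it\sqrt{-\Delta_g}}f$ satisfies $\int_{\mathcal U\times I}|u|^2\gtrsim\rho\,\mathfrak m$. By H\"older's inequality,
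\[
\|u\|_{L^p(M\times I)}^p\gtrsim\lambda^{-O(\varepsilon)}\rho^{1-3a(p/2-1)}\|f\|_p^p .
\]
If $\LS(p)$ holds, the left side is $O(\lambda^{d(p/2-1)-1+\varepsilon}\|f\|_p^p)$. Letting $\lambda\to\infty$ and then $\varepsilon\to0$ gives $(6d-3a)(p/2-1)\ge5$, as claimed.

\begin{thebibliography}{GHLW}
\bibitem[BHR]{BHR} F. Ballesta-Yag\"ue, J. Hickman and H. Roy, \emph{Oscillatory integral operators of arbitrary signature: beyond the universal estimates}, arXiv:2611.26265.
\bibitem[BHS]{BHS} D. Beltran, J. Hickman and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE 13 (2020).
\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem[Bo]{Bo} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. 1 (1991).
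\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
\bibitem[DGGZ]{DGGZ} S. Dai, L. Gong, S. Guo and R. Zhang, \emph{Oscillatory integral operators on manifolds and related Kakeya and Nikodym problems}, arXiv:2310.20122.
\bibitem[GHLW]{GHLW} S. Gan, D. He, X. Li and S. Wu, \emph{On local smoothing estimates for wave equations}, arXiv:2502.05973.
\bibitem[GWX]{GWX} C. Gao, S. Wu and Y. Xi, \emph{Sharp microlocal Kakeya--Nikodym estimates for eigenfunctions with applications}, arXiv:2509.01116.
\bibitem[GLX]{GLX} S. Guo, D. Liu and Y. Xi, \emph{Curved Kakeya sets for generic phases in odd dimensions}, arXiv:2508.17706.
\bibitem[G]{G} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018).
\bibitem[GIOW]{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
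\bibitem[GK]{GK} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015).
\bibitem[HNS]{HNS} Y. Heo, F. Nazarov and A. Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. 206 (2011).
\bibitem[HR]{HR} J. Hickman and K. M. Rogers, \emph{Improved Fourier restriction estimates in higher dimensions}, Camb. J. Math. 7 (2019).
\bibitem[HRZ]{HRZ} J. Hickman, K. M. Rogers and R. Zhang, \emph{Improved bounds for the Kakeya maximal conjecture in higher dimensions}, arXiv:1908.05589.
\bibitem[HZ]{HZ} J. Hickman and J. Zahl, \emph{A note on Fourier restriction and nested polynomial Wolff axioms}, J. Anal. Math. 152 (2024).
\bibitem[KR]{KR} N. H. Katz and K. M. Rogers, \emph{On the polynomial Wolff axioms}, Geom. Funct. Anal. 28 (2018).
\bibitem[MS]{MS} W. P. Minicozzi and C. D. Sogge, \emph{Negative results for Nikodym maximal functions and related oscillatory integrals in curved space}, Math. Res. Lett. 4 (1997).
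\bibitem[O]{O} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, 25 October 2026.
\bibitem[OW]{OW} Y. Ou and H. Wang, \emph{A cone restriction estimate using polynomial partitioning}, J. Eur. Math. Soc. 24 (2022).
\bibitem[S1]{S1} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991).
\bibitem[S2]{S2} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, 2nd ed., Cambridge University Press, 2017.
\bibitem[S3]{S3} C. D. Sogge, \emph{Concerning Nikodym-type sets in 3-dimensional curved spaces}, J. Amer. Math. Soc. 12 (1999).
\bibitem[ST]{ST} J. Solymosi and T. Tao, \emph{An incidence theorem in higher dimensions}, Discrete Comput. Geom. 48 (2012).
\bibitem[T]{T} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).
\bibitem[WW]{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.
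\bibitem[W1]{W1} X. Wang, \emph{On cone restriction estimates in higher dimensions}, arXiv preprint, November 2024.
\bibitem[W2]{W2} X. Wang, \emph{Wave packet density in local smoothing: refinements and limitations}, arXiv:2609.34675.
\bibitem[Wol]{Wol} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).
\bibitem[Won]{Won} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993).
\bibitem[Z]{Z} J. Zahl, \emph{New Kakeya estimates using Gromov's algebraic lemma}, Adv. Math. 380 (2021).
\end{thebibliography}

\end{document}
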